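\documentclass[11pt]{article}

\usepackage[T1]{fontenc}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[most]{tcolorbox}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\iECC}{\mathsf{iECC}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\gate}{\mathsf{gate}}
\newcommand{\base}{\mathsf{base}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Ihat}{\hat{I}}

\begin{document}

\title{The Capacity of Two-Way Message Exchange Over\\ Binary Channels with Adversarial Bit Flips}
\author{Claude}
\date{Autonomous unpublished manuscript}

\sloppy
\maketitle

\begin{abstract}
Alice and Bob want to exchange messages over a binary channel on which an online adversary flips a $p$ fraction of all transmitted bits, divided between the two directions in any way. Positive rate is known to be possible exactly when $p<\frac16$. We determine the optimal rate for every $p$.

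For two messages of equal length, the capacity is $1-H(2p)$ when $p\le\frac{3-\sqrt5}{8}$, and $(1-6p)\log_2\frac{1+\sqrt5}{2}$ from there up to $p=\frac16$. We also determine the capacity region for messages of unequal lengths. In every case, each party needs only as many bits as the Berlekamp--Zigangirov bound requires of a sender with free and noiseless feedback. In our protocol, however, all feedback travels over the corrupted channel and counts toward the length.

The protocol has a fixed length and speaking order, uses only private coins, and fails with probability $2^{-N^{\Omega(1)}}$ at length $N$. The adversary may know both messages and see every coin as soon as it is tossed.
\end{abstract}

\thispagestyle{empty}
\newpage
\tableofcontents
\newpage

\section{Introduction}

Suppose that Alice and Bob each hold a message and that each wants to learn the other's. They share a binary channel, and an adversary may flip a $p$ fraction of everything they transmit. The simplest solution is for each party to send an encoding of its own message. This stops working at $p=\frac18$, where the adversary can flip a quarter of the shorter encoding.

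The parties can do better by using some of their turns for feedback. Gupta, Kalai and Zhang~\cite{GKZ22} showed that feedback can help even when it is corruptible and its length is counted. They called the resulting objects \emph{interactive error correcting codes} ($\iECC$s), and asked what other advantages such codes offer, in particular against bit flips. For the exchange of two messages, Gupta and Zhang~\cite{GZ22,GZ23a} showed that interaction raises the tolerable fraction of flips to $\frac16$, which is optimal~\cite{EGH16}.

These results identify the noise level at which the rate drops to zero. They do not say how many bits are needed below that level. Here feedback appears to be expensive: a long feedback message displaces data, and a short one can be destroyed at little cost. We study the following question.

\begin{center}
\emph{What is the optimal rate of communication when feedback must be paid for and can be corrupted?}
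\end{center}

There is a classical benchmark. Suppose that a sender learns every received bit immediately, reliably and for free. Berlekamp~\cite{Ber64,Ber68} and Zigangirov~\cite{Zig76} proved that her optimal rate against a $\tau$ fraction of flips is
\[
C(\tau)=\begin{cases}
1-H(\tau) & \text{if } 0\le\tau\le\frac{3-\sqrt5}{4},\\[2pt]
(1-3\tau)\log_2\varphi & \text{if } \frac{3-\sqrt5}{4}\le\tau\le\frac13,
\end{cases}
\qquad\text{where } \varphi=\frac{1+\sqrt5}{2}.
\]
We show that two parties exchanging messages can meet this benchmark in both directions at once, with no feedback link other than the corrupted channel itself.

\subsection{Our Results}

We use the model of~\cite{GZ22}. The length $N$ and the speaking order are fixed in advance, the parties have private coins, and the adversary is online and computationally unbounded.

\begin{theorem}\label{thm:sym}
Let $0<p<\frac16$. The supremum of the rates $2k/N$ at which two $k$-bit messages can be exchanged with vanishing error probability against $pN$ adversarial bit flips is exactly $C(2p)$.
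\end{theorem}

Without interaction, the optimal rate is given by the capacity of the one-way online channel~\cite{CJL15}. It agrees with $C(2p)$ up to $p\approx0.040$, so that range of Theorem~\ref{thm:sym} was already known. For every larger $p$, interaction strictly increases the rate. At $p=\frac1{10}$ the rate rises from about $0.176$ to about $0.278$, and at $p=\frac18$ it rises from $0$ to about $0.174$.

Theorem~\ref{thm:sym} is a special case of a complete capacity region. Set
\[
\kappa(\lambda)=1-\log_2(1+2^{-\lambda}),\qquad \lambda_0=3\log_2\varphi,\qquad
\ell(r,p)=\min_{\lambda\ge\lambda_0}\frac{r+\lambda p}{\kappa(\lambda)}.
\]
Up to $o(N)$, the quantity $\ell(r,p)N$ is the number of bits needed to send $rN$ bits against $pN$ flips with free noiseless feedback. Fix $p>0$ and $r_A,r_B\ge0$, and let party $P\in\{A,B\}$ hold a message of $k_P=\lceil r_PN\rceil+2$ bits.

\begin{theorem}\label{thm:main}
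Suppose $\alpha_A+\alpha_B=1$ and $\alpha_P>\ell(r_P,p)$ for both parties. Then there is an exchange protocol of length $N$, in which party $P$ speaks an $\alpha_P$ fraction of the time, whose error probability against $pN$ bit flips is $2^{-\Omega(N^{1/10})}$.
\end{theorem}

\begin{theorem}\label{thm:converse}
Fix $\gamma>0$. If some party $P$ speaks in at most $(\ell(r_P,p)-\gamma)N$ rounds, then the error probability against $pN$ bit flips is $\Omega(1)$. This holds even if both parties have free noiseless feedback.
\end{theorem}

Thus, up to its boundary, the capacity region is
\[
\ell(r_A,p)+\ell(r_B,p)\le1 .
\]
Our contribution is Theorem~\ref{thm:main}. Theorem~\ref{thm:converse} combines known attacks, and we prove it for completeness. Since $\ell(0,p)=3p$, we also obtain a statement about a single message.

\begin{corollary}\label{cor:iecc}
Consider $\iECC$s with private coins and vanishing error that tolerate $pN$ bit flips in total. If Bob sends $(3p+\gamma)N$ bits for some fixed $\gamma>0$, then $\ell(r,p)N+o(N)$ bits from Alice are necessary and sufficient to convey $rN$ bits. That is, this much corruptible feedback is as useful as unlimited noiseless feedback, at every rate.
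\end{corollary}

\subsection{Related Work}

\subsubsection{Codes with Feedback and Online Adversaries}

The bound $C(\tau)$ is due to Berlekamp~\cite{Ber64,Ber68}, and Zigangirov~\cite{Zig76} completed the proof that it is achievable. Spencer and Winkler~\cite{SW92} studied the threshold $\frac13$ as a liar game. Joshi et al.~\cite{JPZBJ22} gave converse bounds for feedback codes with private coins. For online adversaries without feedback, Dey et al.~\cite{DJLS13} introduced the ``babble and push'' attack, and Chen, Jaggi and Langberg~\cite{CJL15} constructed matching codes. Two-way adversarial channels with superimposed real-valued signals were studied in~\cite{ZVJ20}.

For a single message with corruptible feedback, Efremenko et al.~\cite{EKSZ22} obtained resilience $\frac14+10^{-5}$ to bit flips. Gupta and Zhang~\cite{GZ23b} improved the impossibility bound of~\cite{GKZ22} from $\frac27$ to $\frac{13}{47}$.

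\subsubsection{Interactive Coding}

Message exchange is the standard hard instance in interactive coding, a field begun by Schulman~\cite{Sch96}. Over the binary channel, the achievable resilience rose from $\frac18$~\cite{BR11} to $\frac5{39}$~\cite{EKS20} and then to $\frac16$~\cite{GZ22,GZ23a}. These schemes have rate at most a small constant. Work on the rate of interactive coding has mostly concerned noise levels tending to zero~\cite{KR13,Hae14,HV17}.

We borrow the mechanism of Section~\ref{sec:zero} from Gupta and Zhang~\cite{GZ22,GZ23a}. This includes questions and answers, answers at relative distance $\frac23$, and updates whose probabilities are linear in the distance. We also use two standard tools: hashing to select from a decoded list~\cite{Gur03,Lan04}, and decoding by empirical mutual information~\cite{CK11}. The new part is the way these are combined with data transfer so that no rate is lost.

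\section{Technical Overview}

In this section both messages have $k$ bits, the adversary has $E$ flips, and we omit lower order terms. Fix $\lambda\ge\lambda_0$ and write $\kappa=\kappa(\lambda)$. Our goal is to let each party send only $(k+\lambda E)/\kappa$ bits.

The inequality $1-H(f)\ge\kappa-\lambda f$ says that a random codeword delivers $\kappa$ bits of information per position, minus $\lambda$ bits per flip. Fix $m\approx\sqrt N$. We measure noise in units of $m$ flips and information in units of $\lambda m$ bits. Each party first sends a random codeword of length $k/\kappa$. After this \emph{preamble}, the \emph{sum} of what the two parties are still missing is at most the noise spent so far.

The remaining bits form $E/m$ \emph{chunks}. Each chunk has one \emph{slot} per party, of $\lambda m/\kappa\ge3m$ bits. It therefore suffices that a chunk with noise $d$ makes $1-d$ units of progress in total, for either party. When both have caught up, further progress should increase the confidence of both.

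\subsection{A Simpler Task: Short Messages}\label{sec:zero}

We first recall the approach of~\cite{GZ22,GZ23a}. Each party walks on a tree of degree three toward a leaf that describes the messages. Beyond that leaf is an infinite ray, along which the party accumulates confidence. A \emph{question} announces a party's position, and an \emph{answer} says which way to move.

Scale distances so that a slot has length $3$. The possible answers to one question are at distance $2$ from each other, and unrelated words are at distance $\frac32$. A party reacts to a received word as follows.
\begin{itemize}[itemsep=0pt]
\item If it is at distance $D<1$ from an answer to his question, he follows that answer with probability $1-D$.
\item If it is at distance $G<\frac12$ from a question whose asker is in the wrong place, he answers with probability $1-2G$.
\item If it is at distance $G<\frac12$ from a question whose asker is in the right place, he moves toward that place with probability $\frac12-G$.
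\end{itemize}
Whenever he does not answer, he asks. Under noise $d$, an answer is then worth $1-d$ units of progress and a question is worth $\frac12-d$. This accounting is tight, so we cannot reserve any part of a slot for data.

\subsection{From Short Messages to Capacity}

\paragraph{Questions that carry data.}
Each party maintains a list of constantly many candidates for the other's message, and names each candidate by a short hash. The tree is built on these names. We encode a question by a random codeword indexed by the question \emph{and the asker's entire message}. A receiver who has this message on his list recognizes the question. A receiver who does not have it cannot read the question, but for him the same word is a full-rate codeword of the message he is missing. The word is worth at least $\frac12-d$ in both cases, and the sender never needs to know which case holds.

\paragraph{False alarms.}
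A party whose list lacks the true message should sit at a special vertex, $\base$, and receive data. He cannot be sure that he belongs there, so he must listen for an answer $w$ that calls him back. This creates a problem. At $\lambda=\lambda_0$, the most damaging noise rate for data is about $0.191$. By aiming these flips toward $w$, the adversary brings the received word within relative distance $0.309<\frac13$ of $w$. So the adversary can move the receiver using flips that we have already charged for lost information.

Aimed flips are less random than unaimed ones, and so they destroy less information. We show that the surplus pays for $\frac14$ of a unit per false alarm. But returning to $\base$ with an ordinary answer takes a full unit of time.

We therefore insert a vertex, $\gate$, next to $\base$. The answer that sends a party from $\gate$ to $\base$ is itself a data codeword, biased to differ from $w$ in $\frac23$ of the positions. It is as far from $w$ as an ordinary answer, yet it gives up only $1-H(\frac23)\approx0.08$ bits per position. The return trip then costs at most $\frac14$ of a unit. Lemma~\ref{lem:info} proves both estimates.

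\subsection{Discussion}

Our codebook is obtained by the probabilistic method, and the parties take exponential time. The protocol also relies on coins, because a candidate's hash must be chosen after the adversary has placed that candidate on a list. We do not know whether the same rates are achievable with zero error, as the original definition of an $\iECC$ requires. Corollary~\ref{cor:iecc} does not determine the optimal resilience for a single message, where it pays for Bob to send far fewer than $3pN$ bits.

\section{Preliminaries and Definitions}

\paragraph{Notation.}
\begin{itemize}[itemsep=0pt]
\item Logarithms are in base $2$, $H$ denotes entropy, and $z_+=\max(z,0)$. We write $z\pm\xi$ for a number within $\xi$ of $z$.
\item $\Delta$ is Hamming distance. For words of length $M$, we set $\dist(a,y)=3\Delta(a,y)/M$.
\item For words $a,y,e$ of equal length, $\Ihat(a;y\mid e)$ is the conditional mutual information $I(a_i;y_i\mid e_i)$ for a uniformly random position $i$.
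\item Asymptotic notation refers to $N\to\infty$. Constants may depend on all fixed parameters.
\end{itemize}

\subsection{The Berlekamp--Zigangirov Curve}

Let $\eta=\eta(\lambda)=1/(1+2^\lambda)$ and $\kappa=\kappa(\lambda)$. Direct calculation gives
\begin{equation}\label{eq:ids}
\kappa=1+\log(1-\eta),\qquad \kappa'(\lambda)=\eta,\qquad 1-H(\eta)=\kappa-\lambda\eta .
\end{equation}
The function $\kappa$ is increasing and concave, with $\kappa(0)=0$ and $\kappa(\lambda_0)=\log\varphi=\lambda_0/3$. Also $\eta(\lambda_0)=\frac{3-\sqrt5}4$. Hence for all $\lambda\ge\lambda_0$,
\begin{equation}\label{eq:nums}
\lambda\ge3\kappa,\qquad \lambda>2,\qquad \kappa>0.69,\qquad \eta<0.191 .
\end{equation}
By~\eqref{eq:ids}, $\max_{\lambda\ge\lambda_0}(\kappa(\lambda)-\lambda\tau)=C(\tau)$ for $0<\tau\le\frac13$. So $\ell(r/2,p)$ is less than $\frac12$ when $r<C(2p)$, and greater than $\frac12$ when $r>C(2p)$. Theorem~\ref{thm:sym} therefore follows from Theorems~\ref{thm:main} and~\ref{thm:converse}.

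\subsection{Tags and Empirical Information}

View a message $x$ of at most $N$ bits as a polynomial over $\mathbb F_{2^b}$ with coefficients in $\{0,1\}$. A \emph{tag} is a pair $(\sigma,z)\in\mathbb F_{2^b}^2$, and $x$ \emph{matches} it if $x(\sigma)=z$. A \emph{fresh tag of $x$} is $(\sigma,x(\sigma))$ for a uniformly random $\sigma$. Any fixed $x'\ne x$ of the same length matches a fresh tag of $x$ with probability at most $N2^{-b}$.

\begin{lemma}\label{lem:types}
Fix $y,e\in\{0,1\}^M$, and let $c\in\{0,1\}^M$ have independent, identically distributed bits. Then $\E\big[2^{M\Ihat(c;y\mid e)}\big]\le(M+1)^4$.
\end{lemma}

\begin{proof}
The empirical distribution of $(c_i,y_i,e_i)$ takes at most $(M+1)^4$ values. Each value is attained by at most $2^{MH(c_i\mid y_i,e_i)}$ words $c$. Each of these words has probability at most $2^{-MH(c_i)}\le2^{-MH(c_i\mid e_i)}$, where all entropies are empirical. So each value contributes at most $1$ to the expectation.
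\end{proof}

\subsection{Exchange Protocols}

\begin{definition}[Exchange Protocol]
An exchange protocol of length $N$ consists of $N$ rounds. In each round a party fixed in advance sends one bit. Alice holds $x_A\in\{0,1\}^{k_A}$, Bob holds $x_B\in\{0,1\}^{k_B}$, and each may toss private coins at any time. At the end, each outputs a guess for the other's input.

An adversary flips at most $pN$ bits in total. It decides whether to flip a bit knowing that bit, both inputs, all earlier bits, and all coins tossed so far. The error probability is the maximum, over inputs and adversaries, of the probability that some output is wrong.
\end{definition}

The attack in Section~\ref{sec:converse} does not look at the coins. Our results therefore also hold when the coins are hidden.

\section{Exchanging Messages at Capacity}

\subsection{Protocol Outline}

The protocol treats the parties symmetrically. We write $S$ (she) for the party sending a given word and $R$ (he) for the party receiving it. Every definition applies in both directions.

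\paragraph{Parameters.}
Choose $\lambda_A,\lambda_B\ge\lambda_0$ and $\epsilon>0$ so that, with $\kappa_P=\kappa(\lambda_P)$,
\begin{equation}\label{eq:length}
\frac{r_P+\lambda_P(p+2\epsilon)}{\kappa_P}<\alpha_P\qquad\text{for }P\in\{A,B\}.
\end{equation}
Set
\[
m=\lceil\sqrt N\rceil,\qquad b=\lceil N^{1/10}\rceil,\qquad \xi=N^{-1/6},\qquad L=\lceil3/\epsilon\rceil,\qquad T=\lceil(p+2\epsilon)N/m\rceil .
\]
Party $P$ sends a preamble of $n_P=\lceil k_P/\kappa_P\rceil$ bits and then $T$ slots of $M_P$ bits. Here $M_P$ is the least multiple of $3$ that is at least $\lambda_Pm/\kappa_P$. By~\eqref{eq:nums}, $M_P\ge3m$. By~\eqref{eq:length}, $n_P+TM_P<\alpha_PN$ for large $N$. We pad the protocol to length $N$ with rounds that are ignored.

\paragraph{Scores and lists.}
$R$ keeps a \emph{score} $J_R(x)$ for each $x\in\{0,1\}^{k_S}$. Once $J_R(x)\ge k_S+\epsilon N$, he appends $x$ to his \emph{list} $\Lambda_R$ and assigns it a fresh tag, which never changes. Lemma~\ref{lem:code} will ensure that $|\Lambda_R|\le L$.

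\paragraph{The tree.}
Take a binary tree of depth $O(b)$ whose leaves are the pairs $K=(K_A,K_B)$ in which each coordinate is a tag or the symbol $\bot$. Attach the path $\text{root}-\gate-\base$ to its root. Attach an infinite path to each leaf $K$. This path together with $K$ is the \emph{ray} of $K$, and a vertex's \emph{height} on the ray is its distance from $K$. Each party occupies one vertex.

A leaf $K$ is \emph{valid for $R$} if $K_S$ is the tag of a member of $\Lambda_R$ and $x_R$ matches $K_R$. In particular, neither coordinate is $\bot$. A party will only reach positive height on the ray of a leaf that is valid for him.

\paragraph{Keys.}
If $R$ is on the ray of a leaf $K$ that is valid for him, his \emph{key} is $K$. Otherwise his key is a \emph{label} $(v,\vec t,t)$. Here $v$ is his vertex, $\vec t$ is the sequence of tags in $\Lambda_R$, and $t$ is a fresh tag of his own input. There are $2^{O(b)}$ possible keys.

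\paragraph{Words.}
The codebook from $S$ to $R$ has a preamble word $U(x)\in\{0,1\}^{n_S}$ for each $x\in\{0,1\}^{k_S}$. It also has the following words of length $M_S$, which we identify by their indices.

Each key $q$ of $R$ has at most three \emph{signposts}, each pointing to a neighboring vertex.
\begin{itemize}[itemsep=0pt]
\item A leaf $K$ has two. The \emph{outward} signpost $w_K$ points away from the root, and the \emph{inward} signpost points toward it.
\item A label $q$ with $v\in\{\gate,\base\}$ has a single signpost $w_q$, which points toward the root.
\item Any other label $q$ has one signpost for each neighbor of $v$, omitting the neighbor on the ray if $v$ is a leaf. We call the first one $w_q$.
\end{itemize}
For each slot $j$, input $x\in\{0,1\}^{k_S}$ and \emph{seed} $\rho\in\{0,1\}^b$, there are two kinds of \emph{data words of $x$}:
\begin{itemize}[itemsep=0pt]
\item a word $Q_j(x,q,\rho)$ for each label $q$ of $S$;
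\item a \emph{biased word} $B_j(x,q,\rho)$ for each label $q$ of $R$ with $v=\gate$.
\end{itemize}
The signposts and biased words of a key $q$ are \emph{attached} to $q$. The words $Q_j$ are attached to no key.

\paragraph{Questions and answers.}
If the key of $S$ is a leaf $K$, her \emph{question} is the word $w_K$. If her key is a label $q$, her question in slot $j$ is $Q_j(x_S,q,\rho)$ for a fresh random seed $\rho$.

In slot $j$, the \emph{foreign words} of $R$ are all signposts and all slot-$j$ data words of members of $\Lambda_R$, except those attached to his current key. He regards two kinds of foreign words as questions, and interprets them as follows.
\begin{itemize}
\item \emph{A word $w_K$, where $K$ is a leaf.} If $K$ is valid for $R$, the question is \emph{settled} and \emph{suggests} $K$. Otherwise it is \emph{unsettled}, and its answer is the inward signpost of $K$.

\item \emph{A word $Q_j(x,q,\rho)$, where $q=(v,\vec t,t)$ and $x$ matches $t$.} Let $K_S$ be the tag of $x$ in $\Lambda_R$. Let $K_R$ be the first tag in $\vec t$ that $x_R$ matches, or $\bot$ if there is none. Let $u=\base$ if $K_R=\bot$, and $u=K$ otherwise.

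If $v=u$, the question is settled and suggests $K$. Otherwise it is unsettled. If $(v,u)=(\gate,\base)$, its answer is $B_{j+1}(x_R,q,\rho')$ for a fresh seed $\rho'$. In all other cases its answer is the signpost of $q$ that points from $v$ toward $u$.
\end{itemize}
Answers are taken from the codebook from $R$ to $S$.

\subsection{Formal Protocol}

\begin{tcolorbox}[breakable,enhanced,colback=blue!4]
\begin{center}\textbf{Protocol 1: Message Exchange Against $pN$ Bit Flips}\end{center}

\textbf{Preamble.} Each party $S$ sends $U(x_S)$. On receiving $y$, party $R$ sets
\[
J_R(x)=\kappa_Sn_S-\lambda_S\Delta(U(x),y)\qquad\text{for all }x.
\]
He starts at $\base$ and performs Step 4 below.

\medskip
\textbf{Slots $j=1,\dots,2T$.} The parties alternate, beginning with Alice, who sends her question. When $R$ has key $q$ and receives $y$ in slot $j$, he does the following.
\begin{enumerate}
\item \textbf{Measure.} Let $D$ be the least value of $\dist(y,\cdot)$ over the signposts of $q$. Let $e$ be a foreign word nearest to $y$, and let $G=\dist(y,e)$.

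\item \textbf{React.} Use the first case that applies. If none applies, do nothing.
\begin{description}
\item[Case 1: $D<1$.] With probability $1-D$, move as the nearest signpost of $q$ indicates.
\item[Case 2: $G<\frac12$.] If $e$ is a settled question, then with probability $\frac12-G$ take one step toward the leaf it suggests, unless already there. If $e$ is an unsettled question, decide with probability $1-2G$ to answer it. If $e$ is not a question, do nothing.
\item[Case 3: $R$ is at $\gate$.] Move to $\base$ with probability $g=\min\{D-1,\,G-\frac12,\,1\}$.
\end{description}

\item \textbf{Score.} For every $x$, add to $J_R(x)$ the quantity
\[
\max_c\ M_S\cdot\Ihat(c\oplus w_q;\ y\oplus w_q\mid e\oplus w_q).
\]
Here $c$ ranges over all words $Q_j(x,\cdot,\cdot)$ and, if they exist, all words $B_j(x,q,\cdot)$.

\item \textbf{Update.} Append to $\Lambda_R$, with fresh tags, all new $x$ with $J_R(x)\ge k_S+\epsilon N$. Then form a new key.

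\item \textbf{Reply.} If he decided to answer, he sends that answer in the next slot. Otherwise he sends his question.
\end{enumerate}

\textbf{Output.} If the final key of $R$ is a leaf $K$, he outputs a member of $\Lambda_R$ with tag $K_S$. Otherwise his output is arbitrary.
\end{tcolorbox}

\subsection{Analysis}

\subsubsection{The Codebook}

\begin{lemma}\label{lem:code}
For large $N$, there is a codebook with the following properties in each direction and each slot $j$.
\begin{enumerate}[label=(C\arabic*),itemsep=0pt]
\item Two signposts of the same key are at distance $2$. Each $B_j(x,q,\rho)$ is at distance $2\pm\xi$ from $w_q$.
\item Two words not attached to a common key are at distance $\frac32\pm\xi$, unless they are data words of different inputs.
\item Fix $x\ne x'$ and $q$. For all but $N$ seeds $\rho$, the word $Q_j(x,q,\rho)$ is at distance $\frac32\pm\xi$ from every data word of $x'$. The same holds for $B_j(x,q,\rho)$ and the data words of $x'$ not attached to $q$.
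\item In every execution, each list has at most $L$ members.
\end{enumerate}
All distances here are measured by $\dist$.
\end{lemma}

\begin{proof}
Fix a direction and write $M=M_S$. Choose each $w_q$ uniformly. Obtain the other signposts of $q$ by adding $(011)^{M/3}$ and $(101)^{M/3}$ to it. By Hoeffding's inequality, two signposts of different keys violate (C2) with probability $e^{-\Omega(\xi^2M)}=e^{-\Omega(N^{1/6})}$. There are only $2^{O(b)}$ pairs, so we can fix signposts with no violation.

For each $x$, consider the following product distribution. The words $U(x)$ and $Q_j(x,q,\rho)$ are uniform. The word $B_j(x,q,\rho)$ is $w_q$ with each bit flipped with probability $\frac23$. If $\dist(c,w_q)=\frac32\pm\xi$, then the expected distance between $c$ and $B_j(x,q,\rho)$ is $2-\frac13\dist(c,w_q)=\frac32\pm\frac\xi3$. The same union bound therefore shows that the words of $x$ satisfy (C1) and (C2), in all slots, with probability at least $\frac12$.

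We draw the words of $x$ from the product distribution conditioned on this event, independently for different $x$. The conditioning at most doubles the expectation of any nonnegative function of the words of $x$.

For (C3), fix the words of $x'$. Under the product distribution for $x$, the seeds fail independently, each with probability $e^{-\Omega(N^{1/6})}$. So $N$ of them fail with probability at most $2\big(2^be^{-\Omega(N^{1/6})}\big)^N=2^{-\omega(N)}$. This survives a union bound over the $2^{O(N)}$ choices of $(x,x',j,q)$.

For (C4), a \emph{record} consists of a received preamble and a triple $(y,q,e)$ for each slot, with $y$ and $e$ arbitrary strings. There are $2^{2N+o(N)}$ records. Fix one. The final score $J(x)$ computed from it depends only on the words of $x$. The preamble term satisfies
\[
\E\big[2^{\kappa_Sn_S-\lambda_S\Delta(U(x),y)}\big]=1
\]
under the product distribution. Bounding each maximum in Step 3 by a sum and applying Lemma~\ref{lem:types} gives $\E[2^{J(x)}]\le2\cdot2^{O(bT)}=2^{o(N)}$.

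So $x$ reaches the threshold with probability at most $2^{-k_S-\epsilon N+o(N)}$. By independence, the probability that some $L+1$ inputs all reach it is at most $2^{-(L+1)\epsilon N+o(N)}\le2^{-3N}$. With probability $1-o(1)$, this happens for no record. Scores never decrease after the preamble. An execution stopped when a list first exceeds $L$ members could therefore be extended to such a record, so no such execution exists.
\end{proof}

\subsubsection{Paying for False Alarms}

Part (a) of the next lemma says that noise which pulls a party away from $\base$ leaves him extra information. Part (b) says that a biased word makes up for its lower rate by moving him back.

\begin{lemma}\label{lem:info}
Fix $\lambda\ge\lambda_0$ and let $\kappa=\kappa(\lambda)$. Let $a,y,w,e$ be words of length $M$ with $\dist(e,w)=\frac32\pm\xi$ and $\dist(a,e)=\frac32\pm\xi$. Put
\[
f=\Delta(a,y)/M,\quad D=\dist(y,w),\quad G=\dist(y,e),\quad I=\Ihat(a\oplus w;\,y\oplus w\mid e\oplus w).
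\]
\begin{enumerate}[label=(\alph*)]
\item If $\dist(a,w)=\frac32\pm\xi$, then $(I+\lambda f)/\kappa\ge1+\frac14(1-D)_+-o(1)$.
\item If $\dist(a,w)=2\pm\xi$ and $g=\min\{D-1,G-\frac12,1\}\ge0$, then $(I+\lambda f)/\kappa\ge1-\frac g4-o(1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Add $w$ to all four words, so that $w=0$. Regard $a,y,e$ as random bits read at a uniform position, and let $\mu$ be their joint law. Let $\theta=\frac12$ in (a) and $\theta=\frac23$ in (b). Up to $O(\xi)$, we have $\mu(a=1)=\theta$ and $\mu(e=1)=\mu(a\ne e)=\frac12$. These three numbers determine the law of $(a,e)$, and they give $H(a\mid e)=H(\theta)\pm o(1)$. We omit $o(1)$ terms from now on.

Let $\nu$ be the law in which $(y,e)$ is distributed as under $\mu$, and $a$ is $y$ flipped independently with probability $\eta$. Then $-\log\nu(a\mid y,e)=1-\kappa+\lambda\mathbf 1[a\ne y]$. So the Kullback--Leibler divergence $V$ of $\mu$ from $\nu$ is $1-\kappa+\lambda f-H(a\mid y,e)$. This gives
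\begin{equation}\label{eq:div}
I+\lambda f=\kappa+V-(1-H(\theta)).
\end{equation}
Write $c=1-2\eta$, so that $c>0.618$ by~\eqref{eq:nums}. Then
\[
\nu(a=1)=\tfrac12-c\big(\tfrac12-\tfrac D3\big),\qquad \nu(a\ne e)=\tfrac12-c\big(\tfrac12-\tfrac G3\big).
\]
Pinsker's inequality states that $V\ge\frac2{\ln2}(\mu(F)-\nu(F))^2$ for every event $F$.

\emph{(a)} By~\eqref{eq:ids}, $\kappa\le1-\eta$. The function $(1-2\eta)^2/(1-\eta)$ is decreasing on $[0,\frac12]$, so $c^2/\kappa\ge0.47$. Apply Pinsker's inequality to the event $a=1$, noting that $0.47\cdot\frac2{\ln2}>\frac98$:
\[
\frac V\kappa\ \ge\ \frac98\Big(\frac12-\frac D3\Big)^2\ =\ \frac{1-D}4+\frac{(2D-1)^2}{32}.
\]
Together with $V\ge0$ and~\eqref{eq:div}, this proves (a).

\emph{(b)} By~\eqref{eq:div}, we must show that $V+\kappa g/4\ge1-H(\frac23)$. The right side is less than $0.082$, and $\kappa/4>0.17$. If $g\ge\frac12$, then $\kappa g/4>0.085$ and we are done.

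If $g=D-1<\frac12$, then $\nu(a=1)<\frac12$ while $\mu(a=1)=\frac23$. By data processing, $V$ is at least the divergence of a $\frac23$-biased bit from a fair bit, which is $1-H(\frac23)$.

If $g=G-\frac12<\frac12$, then Pinsker's inequality for the event $a\ne e$ gives
\[
V\ \ge\ \frac{2c^2}{\ln2}\cdot\frac{(1-g)^2}9\ \ge\ 0.12(1-2g).
\]
Hence $V+\kappa g/4\ge0.12-0.07g\ge0.085$.
\end{proof}

\subsubsection{Correctness Lemmas}

Fix the inputs and an adversary. An \emph{accident} is one of the following events, in either direction.
\begin{itemize}[itemsep=0pt]
\item The input $x_S$ matches the tag assigned to some $x\ne x_S$ in $\Lambda_R$.
\item $S$ draws a tag of $x_S$ for her label, and some $x\ne x_S$ currently in $\Lambda_R$ matches it.
\item $S$ draws a seed for a data word, and the seed is exceptional in (C3) for some $x'\ne x_S$ currently in $\Lambda_R$.
\end{itemize}
In each case the coin is tossed after the relevant candidates are determined. By (C3) and (C4), the probability that any accident occurs is $O(TLN2^{-b})=2^{-\Omega(N^{1/10})}$.

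Say that $R$ is \emph{informed} if $x_S\in\Lambda_R$. Define the leaf $K^*$ by letting $K^*_S$ be the tag of $x_S$ in $\Lambda_R$ if $R$ is informed, and $\bot$ otherwise. The \emph{target} of a party is $K^*$ if that party is informed, and $\base$ otherwise.

\begin{lemma}\label{lem:honest}
Suppose that no accident has occurred. Consider a slot sent by $S$, before $R$ updates his list.
\begin{enumerate}[label=(\roman*),itemsep=0pt]
\item A leaf is valid for both parties if and only if it equals $K^*$ and both are informed.
\item Suppose $R$ interprets the question determined by $x_S$ and the current key of $S$. If it is settled, then $R$ is informed and it suggests $K^*$. In that case either it is $w_{K^*}$, or $S$ is uninformed and at $\base$.

If it is unsettled, then $S$ is neither at her target nor on its ray. The answer is then a biased word if $S$ is uninformed and at $\gate$, and otherwise a signpost pointing toward her target.
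\item If $R$ gives an answer attached to the current key of $S$, it is the answer described in (ii).
\end{enumerate}
\end{lemma}

\begin{proof}
The only tag in $\Lambda_R$ that $x_S$ can match is its own, and likewise in the other direction. This gives (i).

For (ii), suppose first that the key of $S$ is a leaf $K$, which is then valid for her. By (i), the question is settled exactly when $K=K^*$, and then both parties are informed. Otherwise she is on a wrong ray, and the inward signpost points toward her target.

Suppose next that her key is a label. Her question is foreign only if $R$ is informed. He then computes $K=K^*$, and $u$ is her target. If $u=K^*$, then $K^*$ is valid for her, so $v\ne u$ because her key is a label. Thus the question is settled exactly when $v=u=\base$. The description of the answer is its definition.

For (iii), an answer attached to a leaf $K$ can only be a response to $w_K$. An answer attached to her label $q=(v,\vec t,t)$ is a response to some $Q_j(x,q,\rho)$ in which $x\in\Lambda_R$ matches $t$. With no accident, this forces $x=x_S$. The interpretation does not depend on $\rho$.
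\end{proof}

We now measure progress. If $R$ is informed, let $\psi_R$ be his height if he is on the ray of $K^*$, and minus his distance from $K^*$ otherwise. If $R$ is uninformed, let
\[
\psi_R=-\frac{k_S+\epsilon N-J_R(x_S)}{\lambda_Sm}-(\text{his distance from }\base),
\]
where in this formula only, the edge between $\gate$ and $\base$ has length $\frac14$. An uninformed party has $\psi_R<0$. We will prove that Bob's output is correct, using
\[
\Psi=\psi_B+\min(\psi_A,0).
\]

The word sent in slot $j$ is \emph{useful} if one of the following holds.
\begin{enumerate}[label=(U\arabic*),itemsep=0pt]
\item It is an answer attached to the key of $R$.
\item It is a question $Q_j(\cdot)$, and $R$ is uninformed and at $\base$.
\item It is a question $w_K$, the receiver is Bob, and his key is $K$.
\end{enumerate}
Set $\phi_j=\frac12$ for a useful word, $\phi_j=0$ for any other question, and $\phi_j=-\frac12$ for any other answer. Let $\Phi_j$ be the value of $\Psi+\phi_j$ just before slot $j$ is transmitted. For $j=2T+1$, use the reply that would have been sent.

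Call slot $j\ge2$ \emph{regular} if no list changes in the processing of slots $j-1$ and $j$. Whether slot $j$ is regular is determined by the history and the received word. At most $4L+1$ slots are not regular.

\begin{lemma}\label{lem:drift}
Suppose that the word $a$ is sent in slot $j$, that no accident has occurred so far, and that the received word $y$ makes the slot regular. Let $d=\Delta(a,y)/m$. Then, over the coins that $R$ tosses after receiving $y$,
\[
\E[\Phi_{j+1}-\Phi_j]\ \ge\ \tfrac12-d-o(1).
\]
\end{lemma}

\begin{proof}
Let $\Gamma$ be the expected change in $\Psi$ plus $\E[\phi_{j+1}]$. Up to $o(1)$, we must show that
\[
\Gamma\ge1-d\ \text{ if }\phi_j=\tfrac12,\qquad
\Gamma\ge\tfrac12-d\ \text{ if }\phi_j=0,\qquad
\Gamma\ge-d\ \text{ if }\phi_j=-\tfrac12.
\]
Let $q$ be the key of $R$ and let $\delta=\dist(a,y)$. Since $M_S\ge3m$, we have $\delta\le d$.

Let $\iota\ge0$ be the increase in $\Psi$ due to Step 3, and call $\iota-\Gamma$ the \emph{loss}. A move lowers $\Psi$ by at most $1$, a question has $\phi_{j+1}\ge0$, and an answer has $\phi_{j+1}\ge-\frac12$. So the loss is at most $1-D$ in Case 1, at most $\frac12-G$ in Case 2, and at most $g$ in Case 3. It is at most $0$ when $R$ does nothing.

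By (C1), (C2) and the absence of accidents, every foreign question other than $a$ is at distance at least $\frac32-\xi$ from $a$. The triangle inequality then gives:
\begin{equation}\label{eq:forge}
\text{in Case 2 with $e\ne a$, the loss is at most }(\delta-1)_++\xi .
\end{equation}
We distinguish three situations.

\medskip\noindent\textbf{Situation I:} \emph{$a$ is a signpost of $q$.}

Suppose $\delta\ge1$. In Case 1, the nearest signpost is not $a$, so $D\ge2-\delta$ and the loss is at most $\delta-1$. Case 2 is covered by~\eqref{eq:forge}. In Case 3, $a$ is the only signpost, so $g\le D-1=\delta-1$. Thus $\Gamma\ge1-\delta-\xi$.

Suppose $\delta<1$. Then $R$ follows $a$ with probability $1-\delta$, and he replies with his question. If $a$ is an answer, Lemma~\ref{lem:honest} applied to the previous slot shows that it points toward his target along an edge of length $1$, and that $\psi_R\le-1$. So $\Gamma\ge1-\delta$.

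If $a$ is a question, then both parties have the same leaf as their key, and by Lemma~\ref{lem:honest}(i) this leaf is $K^*$. If $R$ is Bob, following $a$ raises $\Psi$ by $1$, so $\Gamma\ge1-\delta$. If $R$ is Alice, then $\phi_j=0$. She remains on the ray, so her reply satisfies (U3) and $\Gamma\ge\frac12$.

\medskip\noindent\textbf{Situation II:} \emph{$a$ is a biased word attached to $q$, or $a$ satisfies (U2).}

In the first case, Lemma~\ref{lem:honest} applied to the previous slot shows that $R$ is uninformed and at $\gate$. In the second he is uninformed and at $\base$. Since $x_S\notin\Lambda_R$, every foreign word is at distance $\frac32\pm\xi$ from both $a$ and $w_q$. So Lemma~\ref{lem:info} applies with $w=w_q$ and $\lambda=\lambda_S$. The word $a$ appears in the maximum in Step 3 for $x_S$. As $M_S\ge\lambda_Sm/\kappa_S$, we get
\begin{equation}\label{eq:iota}
\iota+d\ \ge\ \frac{M_S}{\lambda_Sm}(I+\lambda_Sf)\ \ge\ \frac{I+\lambda_Sf}{\kappa_S}.
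\end{equation}

In Case 2 we have $G\ge\frac32-\xi-\delta$, so $\Gamma\ge G-\frac12\ge1-\delta-\xi$. Assume now that Case 2 is not the one used.

At $\base$, $R$ crosses an edge of length $\frac14$ with probability $(1-D)_+$. By~\eqref{eq:iota} and Lemma~\ref{lem:info}(a),
\[
\Gamma\ \ge\ \iota-\tfrac14(1-D)_+\ \ge\ 1-d-o(1).
\]
At $\gate$ in Case 1, we have $D\ge2-\xi-\delta$, so $\Gamma\ge D-1\ge1-\delta-\xi$. At $\gate$ in Case 3, inequality~\eqref{eq:iota} and Lemma~\ref{lem:info}(b) give
\[
\Gamma\ \ge\ \iota+\tfrac g4\ \ge\ 1-d-o(1).
\]

\medskip\noindent\textbf{Situation III:} \emph{all remaining words.}

Here $a$ is not attached to $q$, and $\phi_j\le0$. We first make the following claim.
\begin{equation}\label{eq:true}
\text{If $a$ is a question and Case 2 is used with $e=a$, then }\Gamma\ge\tfrac12-\delta .
\end{equation}
If $a$ is unsettled, $R$ answers with probability $1-2\delta$. The answer satisfies (U1), which proves the claim. If $a$ is settled, then by Lemma~\ref{lem:honest}(ii) it suggests his target $K^*$. If he is not on the ray of $K^*$, he gains $1$ with probability $\frac12-\delta$, which again proves the claim.

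Suppose finally that $a$ is settled and he is on that ray. Then $a$ is not $w_{K^*}$, since otherwise $K^*$ would be valid for him and $a$ would be attached to his key. So $S$ is uninformed and at $\base$. The leaf $K^*$ then has a coordinate $\bot$, so $R$ is at height $0$ and his key is a label. He does not move, and his reply satisfies (U2). Hence $\Gamma\ge\frac12$, and~\eqref{eq:true} is proved.

Next we show that throughout Situation III,
\begin{equation}\label{eq:gen}
\Gamma\ \ge\ \iota-\big(\delta-\tfrac12\big)_+-\xi .
\end{equation}
In Case 1 this holds because $D\ge\frac32-\xi-\delta$ by (C2). In Case 2 with $e\ne a$, it follows from~\eqref{eq:forge}. In Case 2 with $e=a$, either $a$ is an answer and $R$ does nothing, or he reacts as in the proof of~\eqref{eq:true}. Neither causes a loss. In Case 3, the move only helps if $R$ is uninformed. If he is informed, then $a$ is foreign, so $g\le G-\frac12\le\delta-\frac12$.

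We can now finish. If $a$ is an answer, then~\eqref{eq:gen} gives $\Gamma\ge-d-\xi$, as required.

If $a$ is a foreign question and $\delta\ge\frac12-\xi$, then~\eqref{eq:gen} gives $\Gamma\ge\frac12-d-2\xi$. If $\delta<\frac12-\xi$, then all signposts of $q$ and all other foreign words are at distance more than $1$ from $y$. So Case 2 is used with $e=a$, and~\eqref{eq:true} applies.

If $a$ is a question that is not foreign, then it is a word $Q_j(x_S,\cdot,\cdot)$ and $R$ is uninformed. As in Situation II, inequality~\eqref{eq:iota} holds. Lemma~\ref{lem:info}(a) then gives $\iota\ge(1-d)_+-o(1)$. By~\eqref{eq:gen},
\[
\Gamma\ \ge\ (1-d)_+-\big(d-\tfrac12\big)_+-o(1)\ \ge\ \tfrac12-d-o(1). \qedhere
\]
\end{proof}

\subsubsection{Main Theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We have already checked the length. Let $E_0$ be the number of flips in the two preambles, and let $d_jm$ be the number in slot $j$. Then $E_0/m+\sum_jd_j\le pN/m$.

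After the preamble, an informed party has $\psi_R\ge-O(b)$. For an uninformed party who received $E'$ flips, the inequality $\kappa_Sn_S\ge k_S$ gives
\[
\psi_R\ \ge\ -\frac{\epsilon N+\lambda_SE'}{\lambda_Sm}\ \ge\ -\frac{\epsilon N}{2m}-\frac{E'}m .
\]
Therefore $\Phi_1\ge-(\epsilon N+E_0)/m-O(b)$.

In a slot that is not regular, each target moves by $O(b)$ and one party moves by at most $1$. The score term can only rise or disappear. Once a party has positive height on the ray of $K^*$, both parties are informed and $K^*$ no longer changes. So $\Phi$ drops by at most $O(b)$ in such a slot. Together these slots cost $O(Lb)=o(T)$.

For a regular slot $j$ that is not preceded by an accident, let $X_j$ be $\Phi_{j+1}-\Phi_j$ minus its expectation given the history and the received word. For all other slots let $X_j=0$. The $X_j$ are martingale differences. They are bounded by a constant, because the score update is determined by the history and the received word. By Azuma's inequality, $\sum_jX_j\ge-\epsilon N/(2m)$ except with probability $e^{-\Omega(T)}$.

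Suppose that this holds and that there is no accident. Summing Lemma~\ref{lem:drift} over the regular slots gives
\[
\Phi_{2T+1}\ \ge\ T-\frac{E_0}m-\sum_jd_j-\frac{3\epsilon N}{2m}-o(T)\ \ge\ \frac{\epsilon N}{2m}-o(T)\ >\ 1 .
\]
So $\psi_B>0$ at the end. Bob is therefore informed and on the ray of $K^*$. No other member of his list has the tag $K^*_A$, so he outputs $x_A$.

Exchanging the names of the parties in the definitions of $\Psi$ and (U3) proves the same for Alice. The total failure probability is $2^{-\Omega(N^{1/10})}$.
\end{proof}

The proof used the bound $N$ on the total length only in counting records and inputs. Any length $O(N)$ works after increasing $L$ by a constant factor. Taking $r_B=0$ and letting $\epsilon$ tend to $0$ slowly therefore gives the sufficiency part of Corollary~\ref{cor:iecc}. Necessity follows from the attack below, which does not depend on Bob's input or on how much he speaks.

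\section{Impossibility Bound}\label{sec:converse}

The attack first adds random noise, as in~\cite{DJLS13}, until Bob is close to learning the message. It then switches to Berlekamp's three-message attack~\cite{Ber64,SW92}.

\begin{proof}[Proof of Theorem~\ref{thm:converse}]
Say that Alice speaks in $n\le(\ell(r,p)-\gamma)N$ rounds, where $r=r_A$. Fix Bob's input, and let Alice's input $x\in\{0,1\}^k$ be uniform. The adversary never corrupts Bob's bits. We allow both parties to see all received bits, which covers the case of noiseless feedback.

For $\lambda\ge\lambda_0$, put $t=r/(1-H(\eta))$. The product $t\eta$ tends continuously to $0$ as $\lambda\to\infty$. Take the least $\lambda\ge\lambda_0$ with $t\eta\le p$. Then either $t\eta=p$ or $\lambda=\lambda_0=3\kappa$. By~\eqref{eq:ids},
\[
\ell(r,p)\ \le\ \frac{r+\lambda p}\kappa\ =\ t+\frac\lambda\kappa(p-t\eta)\ =\ t+3(p-t\eta).
\]
Let $n_1=\min\{n,\lfloor(t-\frac\gamma2)_+N\rfloor\}$ and $n_2=n-n_1$. If $n_2>0$, then $n_2\le(3(p-t\eta)-\frac\gamma2)N+1$. If $n_2=0$, we use $\eta(t-\frac\gamma2)_+<p$. In both cases,
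\begin{equation}\label{eq:budget}
\eta n_1+\lceil n_2/3\rceil\ \le\ pN-\Omega(N).
\end{equation}

\emph{First stage.} The adversary flips each of Alice's first $n_1$ bits independently with probability $\eta$. Let $W$ be the sequence of all bits received in both directions up to this point. Given the earlier part of $W$, each bit from Alice carries at most $1-H(\eta)$ bits of information about $x$, and each bit from Bob carries none. So $H(x\mid W)\ge k-n_1(1-H(\eta))$, which is $\Omega(k)$ if $r>0$.

Let $z$ be the conditional probability, given $W$, that $x$ is not one of its two likeliest values. Then $H(x\mid W)\le\log3+k\,\E[z]$, so $\E[z]=\Omega(1)$ if $r>0$. If $r=0$, then $n_1=0$ and $k=2$, so $z=\frac12$.

\emph{Second stage.} The adversary draws two independent samples of Alice's input and coins from their distribution given $W$. It runs these two copies alongside the real Alice, showing all three the same received bits. Given $W$, the three are independent and identically distributed, and they are independent of Bob's coins. Their inputs are pairwise distinct with probability at least $\E[z^2]=\Omega(1)$.

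The \emph{cost} of each of the three is the number of second-stage rounds in which her bit differs from the delivered bit. The adversary delivers the majority bit until two costs have reached $h=\lceil n_2/3\rceil$. From then on it delivers the bit of the one who reached $h$ second.

At the end, two of the three have cost at most $h$. This is clear if the switch never happens. If it does happen, the one who is followed ends with cost $h$. Each majority round charges at most one of the three, so the one who had not reached $h$ ends with cost at most $n_2-2h\le h$.

If the three inputs are distinct, Bob's output is wrong for at least one of the two with low cost. The attack treats the three symmetrically. So with probability at least $\frac13\E[z^2]=\Omega(1)$, the real Alice has cost at most $h$ and Bob's output differs from her input.

By~\eqref{eq:budget} and Chebyshev's inequality, the first stage uses at most $pN-h$ flips except with probability $o(1)$. An adversary that runs this attack, and stops if its budget is exhausted, therefore causes an error with probability $\Omega(1)$.
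\end{proof}

\begin{thebibliography}{JPZBJ22}
\small

\bibitem[Ber64]{Ber64} E.~R. Berlekamp. \emph{Block coding with noiseless feedback}. PhD thesis, MIT, 1964.

\bibitem[Ber68]{Ber68} E.~R. Berlekamp. Block coding for the binary symmetric channel with noiseless, delayless feedback. In \emph{Error Correcting Codes}, Wiley, 1968.

\bibitem[BR11]{BR11} M.~Braverman and A.~Rao. Towards coding for maximum errors in interactive communication. In \emph{STOC}, 2011.

\bibitem[CJL15]{CJL15} Z.~Chen, S.~Jaggi, and M.~Langberg. A characterization of the capacity of online (causal) binary channels. In \emph{STOC}, 2015. arXiv:1412.6376.

\bibitem[CK11]{CK11} I.~Csisz\'ar and J.~K\"orner. \emph{Information Theory: Coding Theorems for Discrete Memoryless Systems}. Cambridge University Press, second edition, 2011.

\bibitem[DJLS13]{DJLS13} B.~K. Dey, S.~Jaggi, M.~Langberg, and A.~D. Sarwate. Upper bounds on the capacity of binary channels with causal adversaries. \emph{IEEE Transactions on Information Theory}, 2013. arXiv:1204.2587.

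\bibitem[EGH16]{EGH16} K.~Efremenko, R.~Gelles, and B.~Haeupler. Maximal noise in interactive communication over erasure channels and channels with feedback. \emph{IEEE Transactions on Information Theory}, 2016.

\bibitem[EKS20]{EKS20} K.~Efremenko, G.~Kol, and R.~R. Saxena. Binary interactive error resilience beyond $1/8$. In \emph{FOCS}, 2020.

\bibitem[EKSZ22]{EKSZ22} K.~Efremenko, G.~Kol, R.~R. Saxena, and Z.~Zhang. Binary codes with resilience beyond $1/4$ via interaction. In \emph{FOCS}, 2022.

\bibitem[GKZ22]{GKZ22} M.~Gupta, Y.~T. Kalai, and R.~Y. Zhang. Interactive error correcting codes over binary erasure channels resilient to $>\frac12$ adversarial corruption. In \emph{STOC}, 2022. arXiv:2111.04181.

\bibitem[Gur03]{Gur03} V.~Guruswami. List decoding with side information. In \emph{CCC}, 2003.

\bibitem[GZ22]{GZ22} M.~Gupta and R.~Y. Zhang. The optimal error resilience of interactive communication over binary channels. In \emph{STOC}, 2022. arXiv:2110.15395.

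\bibitem[GZ23a]{GZ23a} M.~Gupta and R.~Y. Zhang. Efficient interactive coding achieving optimal error resilience over the binary channel. In \emph{STOC}, 2023. arXiv:2207.01144.

\bibitem[GZ23b]{GZ23b} M.~Gupta and R.~Y. Zhang. Interactive error correcting codes: New constructions and impossibility bounds. In \emph{APPROX/RANDOM}, 2023.

\bibitem[Hae14]{Hae14} B.~Haeupler. Interactive channel capacity revisited. In \emph{FOCS}, 2014.

\bibitem[HV17]{HV17} B.~Haeupler and A.~Velingker. Bridging the capacity gap between interactive and one-way communication. In \emph{SODA}, 2017. arXiv:1605.08792.

\bibitem[JPZBJ22]{JPZBJ22} P.~Joshi, A.~Purkayastha, Y.~Zhang, A.~J. Budkuley, and S.~Jaggi. On the capacity of additive AVCs with feedback. In \emph{ISIT}, 2022.

\bibitem[KR13]{KR13} G.~Kol and R.~Raz. Interactive channel capacity. In \emph{STOC}, 2013.

\bibitem[Lan04]{Lan04} M.~Langberg. Private codes or succinct random codes that are (almost) perfect. In \emph{FOCS}, 2004.

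\bibitem[Sch96]{Sch96} L.~J. Schulman. Coding for interactive communication. \emph{IEEE Transactions on Information Theory}, 1996.

\bibitem[SW92]{SW92} J.~Spencer and P.~Winkler. Three thresholds for a liar. \emph{Combinatorics, Probability and Computing}, 1992.

\bibitem[Zig76]{Zig76} K.~Sh. Zigangirov. On the number of correctable errors for transmission over a binary symmetrical channel with feedback. \emph{Problems of Information Transmission}, 1976.

\bibitem[ZVJ20]{ZVJ20} Y.~Zhang, S.~Vatedka, and S.~Jaggi. Quadratically constrained two-way adversarial channels. arXiv:2001.02575, 2020.

\end{thebibliography}

\end{document}
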